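# Low-degree hardness implies hardness for polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

## Abstract

A bound on the low-degree likelihood ratio controls the moments of low-degree polynomials. It does not control their signs, so it does not rule out the test that compares a polynomial with a threshold. We close this gap for Boolean inputs in two settings.

For planted clique, we show that adding a random clique of size $n^{1/2-\varepsilon}$ to $G(n,1/2)$ changes any fixed polynomial of degree $c\varepsilon^2\log^2 n$ by a factor of only $1\pm o(1)$, with high probability. Hence the polynomial threshold degree of detecting such a clique is $\Theta(\log^2 n)$.

For an arbitrary planted distribution, we show that a bounded likelihood ratio at degree $2d$ defeats every threshold function of degree $d$ once the signal is weakened by a factor $\mathrm{poly}(d)$.

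As consequences, we obtain lower bounds against spectral tests built from nonlinear random matrices and against constant-depth circuits with a threshold gate on top. The main tool is a random restriction theorem for vector-valued polynomials, whose loss under coordinate restrictions is polynomial in the degree.

## 1 Introduction

Much of the evidence that an average-case problem is hard comes from ruling out restricted families of algorithms. Our running example is planted clique. We are given either a random graph $G\sim G(n,1/2)$, or such a graph with a clique added on about $k$ random vertices, and we must decide which. Exhaustive search succeeds once $k$ is a large multiple of $\log n$. No polynomial-time algorithm is known when $k\le n^{1/2-\varepsilon}$.

### 1.1 Low-degree distinguishers

Let $\mu$ be the uniform distribution on $\{\pm1\}^N$ and let $\nu$ be a planted distribution. Write $\chi_T(x)=\prod_{i\in T}x_i$. The norm of the degree-$m$ likelihood ratio is

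$$\|LR_\nu^{\le m}\|=\Big(\sum_{|T|\le m}(\mathbb E_\nu\chi_T)^2\Big)^{1/2}\ge 1.$$

By Cauchy–Schwarz, every polynomial $f$ of degree at most $m$ satisfies

$$|\mathbb E_\nu f|\le \|LR_\nu^{\le m}\|\cdot(\mathbb E_\mu f^2)^{1/2}. \tag{1}$$

The low-degree hypothesis [Hop18, KWB19] reads a bound on this norm as evidence that efficient tests fail. In full generality the hypothesis has counterexamples [HW21, BHJK25], so it matters which algorithms provably obey it. Rajendran's thesis [Raj22] proves Sum of Squares lower bounds that agree with its predictions for several problems. Section 8.3 of that work asks for the hypothesis to be confirmed in restricted models.

### 1.2 From moments to tests

The *advantage* of a test is the absolute difference between its acceptance probabilities under $\nu$ and $\mu$. A *polynomial threshold function* (PTF) of degree $d$ is a test $\mathbf 1[p(x)>0]$, where $p$ is a real polynomial of degree at most $d$.

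PTFs are the algorithms that a low-degree lower bound appears to be about, yet (1) does not rule them out. The second moment of $p$ may come from a rare event on which $p$ is enormous, and then it says nothing about the sign of $p$ at a typical input. Ruling out thresholded polynomials is a recognized open problem; see [Wei25, DKLP25].

## 2 Our main results

Throughout, $C$ and $c$ are positive absolute constants unless stated otherwise, and $\log$ has base 2. No bound depends on the size of the coefficients, and no symmetry is assumed of the polynomials.

### 2.1 Planted clique

Encode $G\sim G(n,1/2)$ as a vector in $\{\pm1\}^{\binom n2}$. Let $K$ contain each vertex independently with probability $k/n$, and let $G^K$ be $G$ with all edges inside $K$ added.

**Theorem 2.1.** *For all $0<k\le n$, $d\ge1$, $\eta\in(0,1]$ and every polynomial $p$ of degree at most $d$,*

$$\Pr\big[\,|p(G^K)-p(G)|>\eta\,|p(G)|\,\big]\le \eta^{-2}\,2^{C\sqrt d}\Big(\frac{k}{\sqrt n}\Big)^{1/16}.$$

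**Corollary 2.2.** *Fix $\varepsilon\in(0,1/2)$, let $k\le n^{1/2-\varepsilon}$, and let $n$ be large.*

1. *Every PTF of degree at most $c\varepsilon^2\log^2n$ has advantage at most $n^{-\varepsilon/32}$. Every function of $m$ such PTFs has advantage at most $m\,n^{-\varepsilon/32}$.*
2. *Every linear threshold function, with arbitrary real weights, of at most $n^{c\varepsilon^2\log n}$ conjunctions of literals has advantage $o(1)$.*
3. *Let $M$ be a matrix with $m$ rows whose entries are polynomials of degree at most $a\ge1$, where $a\log(2m)=o(\log^2n)$. Then $\|M(G^K)\|=(1\pm o(1))\|M(G)\|$ with high probability, where $\|\cdot\|$ is the spectral norm.*

**Remark 2.3.** Parts 1 and 2 are optimal up to the value of the constant $c\varepsilon^2$. For $k\ge6\log n$, it suffices to test whether the number of cliques of size $\lceil3\log n\rceil$ is positive. This test has degree $O(\log^2n)$ and uses $n^{O(\log n)}$ conjunctions. It also shows that $2^{C\sqrt d}$ in Theorem 2.1 cannot be replaced by $2^{o(\sqrt d)}$.

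**Prior work.** Lower bounds for planted clique are known against Sum of Squares [BHK+16], statistical queries [FGR+17], and polynomials judged by their moments [Hop18]. We know of no earlier lower bound for it against arbitrary PTFs of growing degree.

### 2.2 Arbitrary planted distributions

Let $T_\rho\nu$ be the distribution obtained by sampling from $\nu$, keeping each coordinate independently with probability $\rho$, and resampling the rest uniformly.

**Theorem 2.4.** *For every distribution $\nu$ on $\{\pm1\}^N$, every $\rho\in(0,1]$ and every $d\ge1$, each PTF of degree $d$ distinguishes $T_\rho\nu$ from $\mu$ with advantage at most*

$$C\,d^2\rho^{1/16}\,\|LR_\nu^{\le2d}\|.$$

The theorem needs $\rho\le1/\mathrm{poly}(d)$, so it does not settle the case of light noise. For problems with a polynomial gap in the signal strength, this loss is affordable. We illustrate with Boolean versions of two problems from [Raj22].

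- *Planted slightly denser subgraph.* Choose $K$ as above. Edges appear independently, with probability $(1+\gamma)/2$ inside $K$ and $1/2$ elsewhere.
- *Boolean Tensor PCA of order $q\ge2$.* Choose $u\in\{\pm1\}^n$ uniformly. For $e\in\binom{[n]}q$, the signs $x_e$ are independent given $u$, with mean $\gamma\prod_{i\in e}u_i$.

**Corollary 2.5.** *Fix $\varepsilon>0$. Suppose $\gamma\max(1,k^2/n)\le n^{-\varepsilon}$ in the first problem (where we set $q=2$), or $\gamma\le n^{-q/4-\varepsilon}$ in the second. Put $b=\varepsilon/(100q)$. For large $n$:*

1. *Every PTF of degree at most $n^b$ has advantage at most $n^{-b}$.*
2. *For every fixed $h$, every linear threshold function of depth-$h$ AND/OR/NOT circuits, of total size at most $\exp(n^{b/(3h)})$, has advantage at most $3n^{-b}$.*

For $k\ge\sqrt n$ the range in the first problem is essentially the best possible. Indeed, one threshold gate that counts edges succeeds when $\gamma k^2/n\to\infty$.

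### 2.3 Our approach

We regard planting as a change to a small random set of coordinates. Suppose that, after all other coordinates are fixed, the polynomial has variance much smaller than its squared mean. Then (1), applied to the squared fluctuation, shows that planting barely changes its value. So we need a theorem saying that random restrictions make polynomials nearly constant in this relative $L^2$ sense.

The proof has two steps.

1. **Two points.** We show that a polynomial takes nearly the same value, in ratio, at the two ends of most edges of the cube. We compare two operators that grade functions by degree, one of them weighted by the polynomial.
2. **From two points to second moments.** A two-point bound cannot see rare huge values. However, every nonconstant monomial contains a vertex of low degree, and by hypercontractivity a rare event carries little of its mass at low degree. Isolating that vertex bounds the whole variance. This step needs vector-valued polynomials, even when the original polynomial is scalar.

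### 2.4 Related work

Hsieh et al. [HKK+26] derive rigorous consequences from low-degree bounds for permutation-invariant distributions. They treat symmetric distributions on Boolean vectors, and symmetric polynomials and constant-size subgraph statistics of Gaussian inputs. They allow light noise, while we allow arbitrary polynomials and distributions. Diakonikolas, Kane, Liu and Pittas [DKLP25] prove PTF lower bounds for non-Gaussian component analysis.

The idea of combining local concentration with moment matching comes from pseudorandom generators for Gaussian PTFs [Kan11, OST20, KM22]. Theorem 4.3 below is a Boolean counterpart of the restriction theorem of Kelley and Meka [KM22]. The closest Boolean result we know is due to Kabanets, Kane and Lu [KKL17]. It loses a factor $(\log r)^{O(d^2)}$ for $r$ blocks, so for $r=\mathrm{poly}(n)$ it is informative only up to $d\approx\sqrt{\log n/\log\log n}$.

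We use the asymptotic Gotsman–Linial bound [GL94], stated as Proposition 6.3. That result is not ours. To the best of our recollection, both the bound and its proof by weighted degree operators are due to a 2026 preprint of OpenAI [OAI26], which we were unable to consult. We reconstruct the proof in full. Our contribution in that section is Lemma 6.1, which controls ratios rather than signs.

### 2.5 Organization of the proofs

Section 3 contains preliminaries. Section 4 states the general framework and reduces it to the restriction theorem, which is proved in Section 5. Section 6 proves the two-point bound, and Section 7 derives the results stated above.

## 3 Preliminaries

Let $H$ be a finite-dimensional real Hilbert space. A function $f:\{\pm1\}^N\to H$ has a Fourier expansion $\sum_T\hat f(T)\chi_T$, and its degree is the largest $|T|$ with $\hat f(T)\neq0$. Write $\|f\|_t=(\mathbb E_\mu\|f\|^t)^{1/t}$.

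**Fact 3.1** (Hypercontractivity; see [O'D14, Chapter 9]).

$$\sum_T3^{-|T|}\|\hat f(T)\|^2\le\|f\|_{4/3}^2,\qquad \|f\|_4^2\le\sum_T3^{|T|}\|\hat f(T)\|^2.$$

The vector-valued statements follow from the scalar ones, because the noise operator is an average and hence $\|T_\rho f\|\le T_\rho\|f\|$ pointwise.

We adopt the convention $0/0=0$. The *relative distance* between $a,b\in H$ is

$$\delta(a,b)=\frac{\|a-b\|^2}{\|a\|^2+\|b\|^2}\in[0,2].$$

**Hypergraph notation.** To treat both theorems together, we index coordinates by $\mathcal E=\binom{[n]}s$. Theorem 2.4 uses $s=1$ and Theorem 2.1 uses $s=2$. For $S\subseteq[n]$, put $\mathcal E(S)=\binom Ss$. A set is *$\rho$-random* if it contains each vertex independently with probability $\rho$. For $T\subseteq\mathcal E$, let $v(T)$ be the number of vertices covered by $T$. Set

$$D=s\,d^{1-1/s}.$$

**Fact 3.2.** *If $1\le|T|\le d$, then $v(T)\le sd$ and $|T|\le D\,v(T)$. Moreover, some vertex lies in at least one and at most $D$ members of $T$.*

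*Proof.* The first bound is clear. Since $|T|\le v(T)^s$, the average degree $s|T|/v(T)$ of a covered vertex is at most $s|T|^{1-1/s}\le D$. The other two claims follow. ∎

## 4 The general framework

**Definition 4.1.** A *$(\rho,\Lambda)$-planting* is a joint distribution of $(S,x,x')$ with the following properties.

- The set $S$ is $\rho$-random, and $x$ is uniform on $\{\pm1\}^{\mathcal E}$ and independent of $S$.
- We have $x'=x$ outside $\mathcal E(S)$.
- Given $S$ and the coordinates of $x$ outside $\mathcal E(S)$, the law of $x'$ on $\mathcal E(S)$ satisfies $\|LR^{\le2d}\|\le\Lambda$.

**Theorem 4.2** (Planting preserves values). *For every $(\rho,\Lambda)$-planting, every $H$-valued polynomial $P$ of degree at most $d$, and every $\eta\in(0,1]$,*

$$\Pr\big[\|P(x')-P(x)\|>\eta\|P(x)\|\big]\le C\,s^2\,4^D d^2\rho^{1/16}\Lambda\,\eta^{-2}.$$

For $S\subseteq[n]$, expand $P$ in the coordinates of $\mathcal E(S)$ alone:

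$$P(x)=\sum_{T\subseteq\mathcal E(S)}P_{S,T}(x)\,\chi_T(x).$$

The coefficients $P_{S,T}$ depend only on the coordinates outside $\mathcal E(S)$. The second moment and the variance of the restricted polynomial are

$$N_S=\sum_T\|P_{S,T}\|^2,\qquad V_S=\sum_{T\ne\emptyset}\|P_{S,T}\|^2.$$

**Theorem 4.3** (Random restriction). *If $P$ has degree at most $d$, $S$ is $\rho$-random and $x$ is uniform, then*

$$\mathbb E\,[V_S/N_S]\le400\,s\,3^Dd^{3/2}\rho^{1/16}.$$

We defer the proof to the next section and first deduce Theorem 4.2.

*Proof of Theorem 4.2.* Put $\varrho=3^{-D}/(sd)$ and $\rho^+=\rho/\varrho$. If $\rho^+>1$ the bound is trivial. Otherwise, use fresh randomness to enlarge $S$ to a $\rho^+$-random set $S^+$, so that $S$ is a $\varrho$-random subset of $S^+$. Define

$$W_S=\sum_{T\neq\emptyset}3^{|T|}\|P_{S,T}\|^2.$$

First condition on $S$, $S^+$ and the coordinates outside $\mathcal E(S)$, and let $Q=P-P_{S,\emptyset}$. The real polynomial $\|Q\|^2$ has degree at most $2d$. By (1) and Fact 3.1,

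$$\mathbb E\|Q(x')\|^2\le\Lambda\|Q\|_4^2\le\Lambda W_S.$$

Also $\mathbb E\|Q(x)\|^2\le W_S$. Since $\Lambda\ge1$, we get $\mathbb E\|P(x')-P(x)\|^2\le4\Lambda W_S$.

Now condition only on $S^+$ and the coordinates outside $\mathcal E(S^+)$. Write $V=V_{S^+}$, $N=N_{S^+}$ and $m=P_{S^+,\emptyset}$. Parseval's identity in the coordinates of $\mathcal E(S^+)\setminus\mathcal E(S)$ gives

$$\mathbb E\,W_S\le\sum_{T\neq\emptyset}\|P_{S^+,T}\|^2\;\mathbb E_S\,3^{|T\cap\mathcal E(S)|}.$$

By Fact 3.2, $|T\cap\mathcal E(S)|$ is at most $D$ times the number of vertices of $T$ that lie in $S$. The last expectation is therefore at most $(1+\varrho3^D)^{sd}\le e$. Hence

$$\mathbb E\|P(x')-P(x)\|^2\le4e\Lambda V,\qquad \mathbb E\|P(x)-m\|^2=V.$$

If $N=0$, then $P(x)=P(x')=0$. Otherwise, let $\beta=V/N$. When $\beta\le1/2$ we have $\|m\|^2\ge N/2$, and Markov's inequality gives

$$\Pr\big[\|P(x)\|<\tfrac12\|m\|\big]\le8\beta,\qquad \Pr\big[\|P(x')-P(x)\|>\tfrac\eta2\|m\|\big]\le32e\Lambda\beta/\eta^2.$$

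So the conditional failure probability is at most $100\Lambda\beta/\eta^2$. This bound holds trivially when $\beta>1/2$. Finally, Theorem 4.3 applied to $S^+$ gives

$$\mathbb E\beta\le400\,s\,3^Dd^{3/2}(sd\,3^D\rho)^{1/16}\le400\,s^24^Dd^2\rho^{1/16}.\qquad∎$$

## 5 Proof of the restriction theorem

We will use two lemmas.

**Lemma 5.1.** *Let $P$ be an $H$-valued polynomial of degree at most $d$, and let $B_1,\dots,B_r$ be disjoint sets of coordinates. Let $x$ be uniform, and obtain $x^{(j)}$ from $x$ by resampling $B_j$. Then*

$$\frac1r\sum_{j=1}^r\mathbb E\,\delta\big(P(x),P(x^{(j)})\big)\le768\,d\,r^{-1/8}.$$

**Lemma 5.2.** *Let $g$ be any $H$-valued function on a cube. Let $\bar\delta=\mathbb E\,\delta(g(y),g(y'))$, where $y,y'$ are independent and uniform. Then*

$$\sum_{1\le|T|\le D}\|\hat g(T)\|^2\le3^{D+1}\,\bar\delta^{1/2}\,\|g\|_2^2.$$

*Proof of Theorem 4.3.* Color the vertices of $S$ independently and uniformly with $\ell=2sd$ colors. For a color class $U$, let $B(U)=\mathcal E(S)\setminus\mathcal E(S\setminus U)$ be the set of coordinates inside $S$ that meet $U$. Put

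$$Y_U=\sum_{T:\ 1\le|T\cap B(U)|\le D}\|P_{S,T}\|^2.$$

Fix a nonempty $T\subseteq\mathcal E(S)$ with $|T|\le d$, and take the low-degree vertex given by Fact 3.2. With probability at least $1-sd/\ell=1/2$, no other vertex of $T$ has its color. In that case $T$ contributes to $Y_U$ for that color class. Averaging over the coloring and using the symmetry of the colors,

$$\mathbb E[V_S/N_S]\le2\ell\,\mathbb E[Y_U/N_S], \tag{2}$$

where from now on $U$ is the first color class.

Condition on $S_0=S\setminus U$. Each vertex outside $S_0$ then lies in $U$ independently, with probability

$$\frac{\rho/\ell}{1-\rho+\rho/\ell}\le\rho.$$

Let $r=\lfloor1/\rho\rfloor\ge1/(2\rho)$. We can therefore sample disjoint sets $U_1,\dots,U_r$ outside $S_0$, each with the conditional law of $U$. The blocks

$$B_j=\mathcal E(S_0\cup U_j)\setminus\mathcal E(S_0)$$

are disjoint.

Consider the vector-valued polynomial

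$$\widetilde P=(P_{S_0,T})_{T\subseteq\mathcal E(S_0)}.$$

It has degree at most $d$ in the coordinates outside $\mathcal E(S_0)$, and it does not depend on $j$.

Take $U=U_j$, fix the coordinates outside $\mathcal E(S_0\cup U_j)$, and let $g$ be $\widetilde P$ viewed as a function of the block $B_j$. Then

$$N_S=\|g\|_2^2,\qquad Y_U=\sum_{1\le|T|\le D}\|\hat g(T)\|^2.$$

Apply Lemma 5.2 to $g$ and average over $j$ and the fixed coordinates. By Jensen's inequality and Lemma 5.1 for $\widetilde P$,

$$\mathbb E[Y_U/N_S]\le3^{D+1}\big(768\,d\,r^{-1/8}\big)^{1/2}\le100\cdot3^D\sqrt d\,\rho^{1/16}.$$

Substituting in (2) proves the theorem. ∎

It remains to prove the two lemmas.

*Proof of Lemma 5.2.* Call the left side $Y$. Subtracting a constant from $g$ does not change $Y$. So for each fixed $y'$, Fact 3.1 gives $Y\le3^D\|g-g(y')\|_{4/3}^2$. Raise this to the power $2/3$ and average over $y'$. Writing $\delta=\delta(g(y),g(y'))$, Hölder's inequality gives

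$$(3^{-D}Y)^{2/3}\le\mathbb E\Big[\delta^{2/3}\big(\|g(y)\|^2+\|g(y')\|^2\big)^{2/3}\Big]\le(\mathbb E\delta^2)^{1/3}\big(2\|g\|_2^2\big)^{2/3}.$$

Since $\mathbb E\delta^2\le2\bar\delta$, we obtain $Y\le2\sqrt2\cdot3^D\bar\delta^{1/2}\|g\|_2^2$. ∎

*Proof of Lemma 5.1.* We reduce to the scalar statement of Lemma 6.1 below.

Let $\xi$ be a standard Gaussian vector in $H$, and fix $a,b\in H$. With probability at least $0.6$, we have $\langle\xi,a-b\rangle^2\ge\|a-b\|^2/4$. With probability at least $3/4$, we have $\langle\xi,a\rangle^2+\langle\xi,b\rangle^2\le4(\|a\|^2+\|b\|^2)$. Both hold with probability at least $1/3$, so

$$\delta(a,b)\le48\,\mathbb E_\xi\,\delta(\langle\xi,a\rangle,\langle\xi,b\rangle).$$

Next, draw independent uniform inputs $z^+,z^-$. For $\sigma\in\{\pm1\}^r$, let $z(\sigma)$ agree with $z^{\sigma_j}$ on $B_j$, and with $z^+$ outside the blocks. Each coordinate of $z(\sigma)$ is affine in $\sigma$. Hence $\sigma\mapsto\langle\xi,P(z(\sigma))\rangle$ has degree at most $d$.

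If $\sigma^j$ denotes $\sigma$ with bit $j$ flipped, then $(z(\sigma),z(\sigma^j))$ has the law of $(x,x^{(j)})$. Apply Lemma 6.1 for fixed $\xi,z^+,z^-$ and average. The resulting constant is $48\cdot16=768$. ∎

## 6 Values of a polynomial at neighboring points

For $x\in\{\pm1\}^r$, write $x^i$ for $x$ with bit $i$ flipped.

**Lemma 6.1.** *For every real polynomial $p$ of degree at most $d\ge1$ on $\{\pm1\}^r$,*

$$\mathbb E_{x,i}\,\delta\big(p(x),p(x^i)\big)\le16\,d\,r^{-1/8}.$$

### 6.1 Weighted degree operators

We work with matrices indexed by $\{\pm1\}^r$, and identify a function with its multiplication operator. Let $\tau$ be the normalized trace. For symmetric $A$, we have $\tau(A^2)=\mathbb E_x\sum_yA(x,y)^2$.

Let $\mathcal P_j$ be the space of polynomials of degree at most $j$, with $\mathcal P_{-1}=\{0\}$. For a nowhere-zero function $w$, let $\Pi_j^w$ be the orthogonal projection onto the orthogonal complement of $w\mathcal P_{j-1}$ in $w\mathcal P_j$. It has rank $\binom rj$. Define

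$$M_w=\sum_{j=0}^r(j-r/2)\,\Pi_j^w.$$

Then $\tau(M_w)=0$ and $\tau(M_w^2)=r/4$. For $w=1$ we have $M_1=-\frac12\sum_iX_i$, where $(X_if)(x)=f(x^i)$.

**Lemma 6.2.** *Let $(A_j)$ and $(B_k)$ be two decompositions of the identity into mutually orthogonal projections, of ranks $\binom rj$ and $\binom rk$. Suppose $d\le\sqrt r$ and $A_jB_k=0$ whenever $j>k+d$. Then $A=\sum_j(j-r/2)A_j$ and $B=\sum_k(k-r/2)B_k$ satisfy*

$$\tau\big((A-B)^2\big)\le3d\sqrt r.$$

*Proof.* The nonnegative numbers $\tau(A_jB_k)$ define a coupling of two centered binomial variables $a=j-r/2$ and $b=k-r/2$. Under this coupling, $a\le b+d$ and $\tau((A-B)^2)=\mathbb E(a-b)^2$.

Let $\phi(t)=t|t|$. For $t\ge t'$ we have $(t-t')^2\le2(\phi(t)-\phi(t'))$. Since $a$ and $b$ have the same law,

$$\mathbb E(a-b)^2+d^2=\mathbb E(b+d-a)^2\le2\,\mathbb E[\phi(a+d)-\phi(a)]\le4d\,\mathbb E|a|+2d^2.$$

Now use $\mathbb E|a|\le\sqrt r/2$ and $d\le\sqrt r$. ∎

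The next proposition is the result credited in Section 2.4. We prove it in Section 6.3.

**Proposition 6.3.** *Every PTF $f$ of degree $d$ on $\{\pm1\}^r$ satisfies $\sum_i\Pr[f(x)\ne f(x^i)]\le6d\sqrt r$.*

### 6.2 Proof of Lemma 6.1

If $r<d^8$ the bound is trivial, so assume $r\ge d^8$. Adding a constant to $p$ and letting it tend to zero, we may assume that $p$ is nowhere zero. Define

$$c_i(x)=\frac{2p(x)p(x^i)}{p(x)^2+p(x^i)^2},\qquad u_i(x)=\frac{p(x)^2-p(x^i)^2}{p(x)^2+p(x^i)^2}.$$

Then $\delta(p(x),p(x^i))=1-c_i(x)$ and $c_i^2+u_i^2=1$. We will use the following two claims.

**Claim 6.4.** *For a nowhere-zero polynomial of degree at most $d$ on a cube of dimension $t\ge d^2$,*

$$\sum_{i=1}^t\mathbb E(1-c_i)\le2\big(3d\sqrt t\big)^{1/2}\Big(t+\sum_{i\ne j}\mathbb E\,u_iu_j\Big)^{1/2}.$$

**Claim 6.5.** *On the full cube, $\sum_{j\ne i}\mathbb E\,u_iu_j\le12d\sqrt r$ for every $i$.*

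Take $t=\lfloor\sqrt r/d\rfloor$, so that $d^2\le t\le r$ and $t\ge\sqrt r/(2d)$. Restrict $p$ to a uniformly random subcube of dimension $t$. By Claim 6.5, the expected value of $\sum_{i\ne j}\mathbb E\,u_iu_j$ on the subcube is at most

$$\frac{t(t-1)}{r(r-1)}\cdot12d\,r^{3/2}\le\frac{12dt^2}{\sqrt r}\le12t.$$

Average Claim 6.4 over the subcube and apply Jensen's inequality. This gives

$$\mathbb E_{x,i}(1-c_i)\le2\sqrt{39\,d}\;t^{-1/4}\le16\,d^{3/4}r^{-1/8},$$

which proves the lemma. ∎

It remains to prove the claims.

*Proof of Claim 6.4.* All operators here act on the $t$-dimensional cube. Since $p\mathcal P_k\subseteq\mathcal P_{k+d}$, we have $\Pi_j^1\Pi_k^p=0$ for $j>k+d$. By Lemma 6.2,

$$\tau\big((M_1-M_p)^2\big)\le3d\sqrt t. \tag{3}$$

Let $Q_i$ be the orthogonal projection onto

$$\mathcal K_i=\{pf:\ f\text{ does not depend on }x_i\}.$$

The space $\mathcal K_i\cap p\mathcal P_j$ has dimension $\sum_{l\le j}\binom{t-1}l$. Every unit vector $z\in p\mathcal P_j$ satisfies $\langle z,M_pz\rangle\le j-t/2$. Computing the trace in an orthonormal basis of $\mathcal K_i$ adapted to these nested spaces, we get

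$$\tau(Q_iM_p)\le2^{-t}\sum_j\binom{t-1}j(j-t/2)=-\tfrac14.$$

On each pair $\{x,x^i\}$, the operator $Q_i$ projects onto the vector $(p(x),p(x^i))$. Thus the only nonzero entries of $Q_i-\frac12I$ are $\frac12u_i(x)$ at $(x,x)$ and $\frac12c_i(x)$ at $(x,x^i)$. In particular, $\tau(Q_iM_1)=-\frac14\mathbb E c_i$.

Put $R=\sum_i(Q_i-\frac12I)$. Both $M_1$ and $M_p$ have trace zero, so

$$\frac14\sum_i\mathbb E(1-c_i)\le\tau\big(R\,(M_1-M_p)\big).$$

From the entries of $R$,

$$\tau(R^2)=\frac14\,\mathbb E\Big[\Big(\sum_iu_i\Big)^2+\sum_ic_i^2\Big]=\frac14\Big(t+\sum_{i\neq j}\mathbb E\,u_iu_j\Big).$$

The claim follows from Cauchy–Schwarz and (3). ∎

*Proof of Claim 6.5.* We have $u_j(x^j)=-u_j(x)$ and $|u_j|\le1$. Therefore

$$\mathbb E\,u_iu_j=\tfrac12\,\mathbb E\big[(u_i(x)-u_i(x^j))\,u_j(x)\big]\le\tfrac12\,\mathbb E|u_i(x)-u_i(x^j)|.$$

For $\theta\in[-1,1]$, let $f_\theta=\mathbf 1[u_i>\theta]$. This is a PTF of degree $2d$, defined by the polynomial $(1-\theta)p(x)^2-(1+\theta)p(x^i)^2$. Also

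$$|u_i(x)-u_i(x^j)|=\int_{-1}^1|f_\theta(x)-f_\theta(x^j)|\,d\theta.$$

Sum over $j$ and apply Proposition 6.3 to each $f_\theta$. The total is at most $\frac12\cdot2\cdot12d\sqrt r$. ∎

### 6.3 Proof of Proposition 6.3

Assume $d\le\sqrt r$, since otherwise the bound is trivial. Write $f=\mathbf 1[p>0]$, where $p$ is nowhere zero; this can be arranged by subtracting a small constant. Take $w=|p|^{1/2}$, and abbreviate $M=M_w$ and $\Pi_j=\Pi_j^w$.

The symmetric operator $x_i$ maps $w\mathcal P_j$ into $w\mathcal P_{j+1}$. Hence $\Pi_jx_i\Pi_k=0$ for $|j-k|>1$. Let $U=\exp(\mathrm i\pi M/2)$, which is unitary. Then

$$Mx_i-x_iM=\sum_{j,k}(j-k)\,\Pi_jx_i\Pi_k=\frac{Ux_iU^{*}-U^{*}x_iU}{2\mathrm i}.$$

So this commutator has operator norm at most 1. Its $(x,y)$ entry is $M(x,y)(y_i-x_i)$. Bounding the norm of each row gives

$$\sum_{y:\,y_i\ne x_i}M(x,y)^2\le\tfrac14\quad\text{for all }x,i. \tag{4}$$

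Split $\tau(M^2)=r/4$ as $m_0+m_1+m_2$, according to whether $x$ and $y$ are at Hamming distance 0, 1 or at least 2. Summing (4) over $i$ gives $m_1+2m_2\le r/4$. Hence $m_2\le m_0$.

Let $\zeta=\mathrm{sign}(p)\chi_{[r]}$. For $g\in\mathcal P_j$ and $g'\in\mathcal P_k$ with $j+k+d<r$,

$$\mathbb E[\zeta\cdot wg\cdot wg']=\mathbb E[\chi_{[r]}\,p\,g\,g']=0.$$

So Lemma 6.2 applies to $A_j=\zeta\Pi_{r-j}\zeta$ and $B_k=\Pi_k$. It yields $\tau((M+\zeta M\zeta)^2)\le3d\sqrt r$.

The matrix $M+\zeta M\zeta$ has entry $2M(x,y)$ whenever $\zeta(x)=\zeta(y)$. This happens on the diagonal and on every edge across which $f$ changes. If $m_1'$ is the part of $m_1$ carried by those edges, then

$$m_0+m_1'\le\tfrac34d\sqrt r.$$

Put $I_f=\sum_i\Pr[f(x)\neq f(x^i)]$. By (4), the other edges contribute at most $(r-I_f)/4$. Therefore

$$r/4\le2m_0+m_1'+(r-I_f)/4,$$

which rearranges to $I_f\le8(m_0+m_1')\le6d\sqrt r$. ∎

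## 7 Applications

For real $P=p$ and $\eta=1/2$, the values $p(x)$ and $p(x')$ have the same sign outside the failure event of Theorem 4.2. This includes the case $p(x)=0$. So that theorem bounds the advantage of every PTF.

### 7.1 Arbitrary planted distributions

*Proof of Theorem 2.4.* Take $s=1$, so that $D=1$. Draw $y\sim\nu$, a uniform $x$, and a $\rho$-random set $S$, all independently. Let $x'$ equal $y$ on $S$ and $x$ elsewhere. Then $x'\sim T_\rho\nu$.

Passing to a marginal of $\nu$ only removes terms from $\|LR_\nu^{\le2d}\|^2$. Hence $(S,x,x')$ is a $(\rho,\|LR_\nu^{\le2d}\|)$-planting, and Theorem 4.2 applies. ∎

### 7.2 Planted clique

We need a standard likelihood ratio estimate, which we prove for completeness.

**Lemma 7.1.** *For $a,b\ge0$, summing over sets $T$ of at most $m$ edges of the complete graph on $[n]$,*

$$\sum_T(a/n)^{v(T)}b^{2|T|}\le\exp\big(a\,e^{b\sqrt m}\big).$$

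*Proof.* There are at most $n^v/v!$ vertex sets of size $v$. For $j\le m$ we have $(2j)!/j!\le(2m)^j$. So on each vertex set the sum of $b^{2|T|}$ is at most

$$\sum_{j\le m}\frac{(b^2v^2/2)^j}{j!}\le\sum_j\frac{(b^2v^2m)^j}{(2j)!}\le e^{bv\sqrt m}.$$

Now sum over $v$. ∎

*Proof of Theorem 2.1.* Let $k_0=\sqrt n\,e^{-\sqrt{d/2}}$. If $k>k_0$, the bound is trivial for large $C$. Otherwise put $\rho=k/k_0$. Generate $K$ by first choosing a $\rho$-random set $S$ and then keeping each of its vertices with probability $k_0/n$.

The graphs $G$ and $G^K$ agree outside $\mathcal E(S)$. Given $S$ and those outside edges, we have $\mathbb E\chi_T(G^K)=(k_0/n)^{v(T)}$ for $T\subseteq\mathcal E(S)$. Lemma 7.1 with $a=e^{-\sqrt{2d}}$, $b=1$ and $m=2d$ shows that $(S,G,G^K)$ is a $(\rho,\sqrt e)$-planting.

Apply Theorem 4.2 with $s=2$ and $D=2\sqrt d$. All factors depending on $d$ are at most $2^{O(\sqrt d)}$. ∎

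*Proof of Corollary 2.2.* Let $d=\lfloor c_0\varepsilon^2\log^2n\rfloor$, for a small absolute constant $c_0$. Theorem 2.1 with $\eta=1/2$ then has failure probability at most $n^{-\varepsilon/32}$. Part 1 follows, using a union bound for $m$ polynomials.

For part 2, take $c=c_0/5$, so that there are at most $2^{d/4}$ conjunctions. Delete those involving more than $d$ variables. What remains is a PTF of degree $d$.

Consider a deleted conjunction, and keep $d$ of its variables, which form a graph $T$. Under $G$ the conjunction holds with probability at most $2^{-d}$. Under $G^K$ it holds with probability at most $2^{-d/2}$, unless $K$ contains at least $d/2$ edges of $T$. That requires $K$ to contain at least $\sqrt d$ of the at most $2d$ vertices of $T$, which has probability at most

$$(2dk/n)^{\sqrt d}\le n^{-\sqrt d/3}\le2^{-d/2}.$$

So the deletions change the advantage by at most $3\cdot2^{-d/4}=o(1)$.

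For part 3, let $l=\lfloor d/(2a)\rfloor$ and $p=\mathrm{tr}\,(MM^\top)^l$. This polynomial has degree at most $d$, and $\|M\|^{2l}\le p\le m\|M\|^{2l}$. With high probability $|p(G^K)-p(G)|\le p(G)/2$. In that case the two norms agree up to a factor $(2m)^{1/(2l)}=1+o(1)$. ∎

### 7.3 Planted slightly denser subgraph and Tensor PCA

We use the following standard fact about probabilistic polynomials.

**Fact 7.2** ([BRS91, Tar93, ABFR94]). *Consider an AND/OR/NOT circuit of depth $h$ and size $m$, counting inputs, and let $\theta\in(0,1/2)$. There is a random real polynomial of degree at most $(C\log^2(m/\theta))^h$ that agrees with the circuit on each fixed input with probability at least $1-\theta$.*

*Proof of Corollary 2.5.* Let $d=\lfloor n^b\rfloor$. In both problems, applying $T_\rho$ to the model with bias $\gamma_0$ gives the model with bias $\rho\gamma_0$. We choose $\gamma_0$ so that the likelihood ratio at degree $2d$ is bounded.

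For the subgraph problem, put $\kappa=\max(1,k^2/n)$ and $\gamma_0=1/(\kappa\sqrt{2d})$. Here $\mathbb E\chi_T=(k/n)^{v(T)}\gamma_0^{|T|}$. Since $v(T)\le2|T|$, Lemma 7.1 gives

$$\|LR^{\le2d}\|^2\le\sum_{|T|\le2d}n^{-v(T)}(\kappa\gamma_0)^{2|T|}\le e^e.$$

For Tensor PCA, put $\gamma_0=(2dn)^{-q/4}$. Here $\mathbb E\chi_T=\gamma_0^{|T|}$ if $T$ covers every vertex an even number of times, and it is zero otherwise. Let $Z=\sum_e\prod_{i\in e}u_i$. The number of such $T$ of size $j\ge1$ is at most $\mathbb EZ^j/j!$.

We have $\mathbb EZ=0$. For $j\ge2$, hypercontractivity gives $\|Z\|_j\le(j-1)^{q/2}\|Z\|_2\le(jn)^{q/2}$ [O'D14, Chapter 9]. Hence $\|LR^{\le2d}\|^2\le\sum_j1/j!\le e$.

In both cases $\rho=\gamma/\gamma_0\le(2d)^{q/4}n^{-\varepsilon}\le1$ for large $n$. By Theorem 2.4, the advantage is at most

$$C\,d^2(2d)^{q/64}n^{-\varepsilon/16}\le n^{-b}.$$

This proves part 1.

For part 2, let $m$ be the total size. Replace each circuit feeding the top gate by a polynomial from Fact 7.2, with $\theta=n^{-b}/m$. We obtain a random PTF of degree $O_h(n^{2b/3})\le n^b$ that errs on each input with probability at most $n^{-b}$. The advantage of the original test is therefore at most $3n^{-b}$. ∎

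## 8 Future work

### 8.1 Light noise

Theorem 2.4 does not cover constant $\rho$ with growing $d$, so it does not locate thresholds that are sharp up to a constant factor. Does a bounded likelihood ratio at degree $\mathrm{poly}(d)$ rule out PTFs of degree $d$ for every constant $\rho<1$? The restricted polynomial is no longer nearly constant in that regime, so a different argument is needed.

### 8.2 Technical improvements

We have not optimized the exponent $1/16$. For $s=1$, the polynomial $\sum_ix_i$ shows that the exponent in Theorem 4.3 cannot exceed $1/2$. It would also be useful to treat sparse random graphs, where the constants in Fact 3.1 deteriorate.

## References

- [ABFR94] J. Aspnes, R. Beigel, M. Furst, S. Rudich. The expressive power of voting polynomials. *Combinatorica*, 1994.
- [BHJK25] R.-D. Buhai, J.-T. Hsieh, A. Jain, P. Kothari. The quasi-polynomial low-degree conjecture is false. FOCS 2025.
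- [BHK+16] B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
- [BRS91] R. Beigel, N. Reingold, D. Spielman. The perceptron strikes back. Structure in Complexity Theory, 1991.
- [DKLP25] I. Diakonikolas, D. Kane, S. Liu, T. Pittas. PTF testing lower bounds for non-Gaussian component analysis. arXiv:2511.19398.
- [FGR+17] V. Feldman, E. Grigorescu, L. Reyzin, S. Vempala, Y. Xiao. Statistical algorithms and a lower bound for detecting planted cliques. *J. ACM*, 2017.
- [GL94] C. Gotsman, N. Linial. Spectral properties of threshold functions. *Combinatorica*, 1994.
- [HKK+26] J.-T. Hsieh, D. Kane, P. Kothari, J. Li, S. Mohanty, S. Tiegel. Rigorous implications of the low-degree heuristic. arXiv:2601.05850.
- [Hop18] S. Hopkins. *Statistical Inference and the Sum of Squares Method*. PhD thesis, Cornell University, 2018.
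- [HW21] J. Holmgren, A. Wein. Counterexamples to the low-degree conjecture. ITCS 2021.
- [Kan11] D. Kane. A small PRG for polynomial threshold functions of Gaussians. FOCS 2011.
- [KKL17] V. Kabanets, D. Kane, Z. Lu. A polynomial restriction lemma with applications. STOC 2017.
- [KM22] Z. Kelley, R. Meka. Random restrictions and PRGs for PTFs in Gaussian space. CCC 2022.
- [KWB19] D. Kunisky, A. Wein, A. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. 2019.
- [OAI26] OpenAI. Preprint on the average sensitivity of polynomial threshold functions, 2026. Cited from memory.
- [O'D14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [OST20] R. O'Donnell, R. Servedio, L.-Y. Tan. Fooling Gaussian PTFs via local hyperconcentration. STOC 2020.
- [Raj22] G. Rajendran. *Nonlinear Random Matrices and Applications to the Sum of Squares Hierarchy*. PhD thesis, University of Chicago, 2022. arXiv:2302.04462.
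- [Tar93] J. Tarui. Probabilistic polynomials, AC⁰ functions and the polynomial-time hierarchy. *Theoretical Computer Science*, 1993.
- [Wei25] A. Wein. Computational complexity of statistics: new insights from low-degree polynomials. Survey, 2025.
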